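\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calq}{\mathcal{Q}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\calz}{\mathcal{Z}}
\newcommand{\Z}{\mathbb{Z}}
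\newcommand{\F}{\mathbb{F}}
\newcommand{\hl}[2]{\operatorname{lim}^{#2}_{#1}}
\newcommand{\ov}{\overline}

\title[Existence and uniqueness of linking systems]
{Existence and uniqueness of linking systems:\\ a short proof via transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Chermak's theorem that every saturated fusion
system has a unique centric linking system, and of Oliver's stronger theorem
that the higher limits of the center functor vanish in degrees at least $2$,
and also in degree $1$ when $p$ is odd. The vanishing theorem is derived
directly from the saturation axioms. The main point is that the pieces of a
filtration by Thompson subgroups are closed under transfer when $p$ is odd,
and fail to be so only by groups of order $2$ when $p=2$.
\end{abstract}

\maketitle

The classifying space of a saturated fusion system is built from a centric
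linking system, so one needs to know that a linking system exists and that
there is only one. Both statements were proven by Chermak \cite{Ch}. Oliver
\cite{O} recast that proof in terms of the obstruction theory of
\cite{BLO2}. He showed that for every saturated fusion system $\calf$ over a
finite $p$-group, the center functor $\calz_\calf$ on the centric orbit
category satisfies
\begin{equation*}
\hl{\calo(\calf^c)}{k}(\calz_\calf)=0\quad\text{for all }k\ge k(p),
\qquad\text{where}\quad
k(p)=\begin{cases}2&\text{if $p=2$,}\\ 1&\text{if $p$ is odd.}\end{cases}
\tag{$*$}
\end{equation*}
Our aim is to give a short and elementary proof of $(*)$. It appears below
as Theorem \ref{t:main}.

Fusion systems, introduced by Puig, axiomatize the conjugation maps between
subgroups of a Sylow $p$-subgroup $S$ of a finite group $G$. A centric
linking system $\call$ retains, for subgroups $P\le S$ which are large
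enough, part of the information lost on passing from an element of $G$ to
the map which it induces on $P$. The part retained is measured by $Z(P)$,
which is why the center functor controls the problem. The definitions are
recalled in Section \ref{s:back}; see \cite{AKO} for a general account.

The proofs in \cite{Ch} and \cite{O} filter the centric subgroups by means
of the Thompson subgroup. An induction then reduces the problem to groups
generated by best offenders, which are handled using \cite{MS}, and hence
the classification of finite simple groups. Glauberman and Lynd \cite{GL1}
removed the classification. They keep the reductions of \cite{O}, and finish
with Glauberman's norm argument \cite{Gl}. When $p=2$, they also need a
detailed study of offenders and cocycles, and McLaughlin's classification
\cite{McL} of irreducible groups generated by transvections over $\F_2$.
Lynd \cite{Ly} has recently extended the inductive argument to other
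functors, mainly at odd primes.

The proof of $(*)$ given here keeps the filtration, but needs no reduction
to a minimal counterexample. It does not use the theory of offenders,
replacement theorems, models for constrained fusion systems, or any
classification theorem. Its only prerequisites are the saturation axioms,
elementary group theory, and projective resolutions.

We first record the three main theorems of \cite{O}, which follow from $(*)$
just as they do there.

\begin{Th}[Chermak]\label{ThA}
Let $\calf$ be a saturated fusion system over a finite $p$-group. Then there
is a centric linking system associated to $\calf$, and any two are
isomorphic.
\end{Th}

\begin{proof}
By \cite[Proposition 3.1]{BLO2}, there is a class in
$\hl{}{3}(\calz_\calf)$ which is zero if and only if $\calf$ has a centric
linking system, and in that case $\hl{}{2}(\calz_\calf)$ acts freely and
transitively on the set of their isomorphism classes. Both groups are zero
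by Theorem \ref{t:main}.
\end{proof}

\begin{Th}\label{ThB}
Let $\calf$ be a saturated fusion system with centric linking system
$\call$. The functor $P\mapsto BP$ from $\calo(\calf^c)$ to the homotopy
category lifts to a functor into spaces, uniquely up to homotopy equivalence
of liftings. The homotopy colimit of the lifting is homotopy equivalent to
$|\call|$, so its $p$-completion is the classifying space of $\calf$.
\end{Th}

\begin{proof}
By \cite[Proposition 4.6]{BLO3}, equivalence classes of liftings correspond
bijectively to isomorphism classes of centric linking systems, and the
homotopy colimit of a lifting is equivalent to the nerve of the
corresponding linking system. Now apply Theorem \ref{ThA}.
\end{proof}

Let $\Out(S,\calf)$ be the group of fusion preserving automorphisms of $S$
modulo $\Aut_\calf(S)$. Let $\Out_{\mathrm{typ}}(\call)$ be the group of
natural isomorphism classes of those self-equivalences of $\call$ which
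preserve the distinguished subgroups $\delta_P(P)$.

\begin{Th}\label{ThC}
Let $\calf$ be a saturated fusion system over $S$ with centric linking
system $\call$. The restriction map
$\mu_\call\colon\Out_{\mathrm{typ}}(\call)\to\Out(S,\calf)$ is onto, and is
bijective when $p$ is odd.
\end{Th}

\begin{proof}
By \cite[Proposition III.5.12]{AKO}, the kernel of $\mu_\call$ is isomorphic
to $\hl{}{1}(\calz_\calf)$, and $\mu_\call$ is onto if
$\hl{}{2}(\calz_\calf)=0$. Now apply Theorem \ref{t:main}.
\end{proof}

Here is the idea of the proof of $(*)$. The essential pieces of the
filtration are subfunctors of a fixed point functor $P\mapsto V^P$, where $V$
is a module over $\F_p$ for a finite group. Any such subfunctor which is
closed under transfer is acyclic. A counting argument (Lemma \ref{l:key})
shows that for odd $p$, the transfer is zero at each step where the Thompson
subgroup changes. So the pieces are themselves closed under transfer, and
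all of their higher limits vanish at once. When $p=2$, the same count shows
that a piece becomes closed under transfer after some of its zero values are
replaced by groups of order $2$. What has been added is a subquotient of the
constant functor $\F_2$, and is acyclic too. Each piece is thus the kernel
of a surjection between acyclic functors, which explains why $k(2)=2$.

Several of the ingredients are due to others. The filtration is a variant of
Chermak's, and the division into two cases in the proof of Theorem
\ref{t:main} follows \cite[Theorem 3.4]{O}. The relevance of vanishing
transfers (norms), and of transvections when $p=2$, was discovered by
Glauberman and Lynd \cite{GL1}. That transfers force acyclicity is a theorem
of Jackowski and McClure \cite{JM}. It is applied in \cite{O} to the whole
fixed point functor, and by D\'\i az and Park \cite{DP} to truncated Mackey
functors on fusion systems. What is new here, as far as we know, is its
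application to the individual pieces of the filtration, together with the
two-term resolution at $p=2$ (Proposition \ref{p:trunc}). The lemmas in
Section \ref{s:back} are essentially known, but we prove them so that the
proof of $(*)$ is complete.

\section{Notation and background}\label{s:back}

Fix a prime $p$. We write $c_g(x)=gxg^{-1}$ and ${}^gP=c_g(P)$. Modules, and
centers when regarded as modules, are written additively. For an abelian
group $D$, we set $\Omega_i(D)=\{x\in D\mid p^ix=0\}$.

A \emph{functor on} a finite category $\calc$ always means a contravariant
functor to abelian groups. Its higher limits are
$\hl{\calc}{k}(F)=\Ext^k(\Z,F)$, where $\Z$ is the constant functor, and $F$
is \emph{acyclic} if these vanish for all $k\ge1$. The representable
functors $\Z[\Mor_\calc(-,P)]$ are projective generators, since
$\Hom(\Z[\Mor_\calc(-,P)],F)\cong F(P)$. By the long exact sequence,
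$\hl{}{k}(F)=0$ if $F$ has a finite filtration such that $\hl{}{k}$ vanishes
on each quotient.

A \emph{fusion system} $\calf$ over a finite $p$-group $S$ has the subgroups
of $S$ as objects and certain injective homomorphisms as morphisms. These
include all maps induced by conjugation in $S$, and each morphism is an
isomorphism in $\calf$ followed by an inclusion. Let $P^\calf$ be the
isomorphism class of $P$ in $\calf$. One calls $P$ \emph{fully normalized}
or \emph{fully centralized} if it maximizes $|N_S(-)|$ or $|C_S(-)|$,
respectively, on $P^\calf$. One calls $P$ \emph{centric} if each member of
$P^\calf$ contains its centralizer in $S$. The set $\calf^c$ of centric
subgroups is closed under overgroups.

\begin{Defi}[\cite{BLO2}]
The fusion system $\calf$ is \emph{saturated} if it has the following
properties.
\begin{enumerate}
\item[(I)] Each fully normalized subgroup $P$ is fully centralized, and
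$\Aut_S(P)$ is a Sylow $p$-subgroup of $\Aut_\calf(P)$.
\item[(II)] Each $\varphi\in\Hom_\calf(P,S)$ with fully centralized image
extends to a morphism in $\calf$ defined on
$\{g\in N_S(P)\mid \varphi c_g\varphi^{-1}\in\Aut_S(\varphi(P))\}$.
\end{enumerate}
\end{Defi}

From now on, $\calf$ is saturated. On comparing $|C_S(-)|$ with $|Z(-)|$, we
see that $P$ is centric if and only if it is fully centralized and
$C_S(P)\le P$. Also, if $Y$ is fully normalized and $Y'\in Y^\calf$, then
\begin{equation}\label{e:move}
\text{there is $\chi\in\Hom_\calf(N_S(Y'),S)$ such that $\chi(Y')=Y$.}
\end{equation}
Indeed, by (I) and Sylow's theorem, some isomorphism $Y'\to Y$ in $\calf$
conjugates $\Aut_S(Y')$ into $\Aut_S(Y)$, and it extends by (II).

\begin{Defi}[\cite{BLO2}]
(a) The \emph{centric orbit category} $\calo=\calo(\calf^c)$ has object set
$\calf^c$, and $\Mor_\calo(P,Q)=\Inn(Q)\backslash\Hom_\calf(P,Q)$. The
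\emph{center functor} $\calz_\calf$ on $\calo$ takes $P$ to $Z(P)$, and
takes the class $[\varphi]$ of $\varphi\colon P\to Q$ to the restriction of
$\varphi^{-1}$ to $Z(Q)\le Z(\varphi(P))$.

(b) A \emph{centric linking system} associated to $\calf$ consists of a
category $\call$ with object set $\calf^c$, a functor
$\pi\colon\call\to\calf$ which is the inclusion on objects, and
monomorphisms $\delta_P\colon P\to\Aut_\call(P)$. One requires that $Z(P)$
act freely on $\Mor_\call(P,Q)$ through $\delta_P$, and that $\pi$ identify
the orbit set with $\Hom_\calf(P,Q)$. One also requires, for $g\in P$ and
$\psi\in\Mor_\call(P,Q)$, that $\pi(\delta_P(g))=c_g$ and
$\psi\,\delta_P(g)=\delta_Q(\pi(\psi)(g))\,\psi$.
\end{Defi}

Linking systems will not appear again. We need two facts about $p$-groups.

\begin{Lem}\label{l:pgp}
Let $R$ be a finite $p$-group.
\begin{enumerate}
\item[(a)] If $P<R$, then $P<N_R(P)$.
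\item[(b)] If $Y\trianglelefteq R$ and $C_R(Y)\le Y$, then each
$\alpha\in\Aut(R)$ which is the identity on $Y$ has $p$-power order.
\end{enumerate}
\end{Lem}

\begin{proof}
Point (a) holds in every nilpotent group. In (b), $x$ and $\alpha(x)$ act in
the same way on $Y$ for each $x\in R$. So $\alpha(x)=xz$ for some
$z\in Z(Y)$, and $\alpha^{|Y|}(x)=xz^{|Y|}=x$.
\end{proof}

The next lemma is a standard form of the extension axiom (compare
\cite[A.8]{BLO2}).

\begin{Lem}\label{l:ext}
Fix $Y,P\in\calf^c$, and let $\Out_\calf(Y)$ act on $X_P=\Mor_\calo(Y,P)$ by
$g\cdot x=x\circ g^{-1}$. For each $R\le S$ with $Y\trianglelefteq R$,
restriction to $Y$ is a bijection from $\Mor_\calo(R,P)$ onto the fixed set
of $\Out_R(Y)$ in $X_P$.
\end{Lem}

\begin{proof}
A class $[\varphi]\in X_P$ is fixed by $\Out_R(Y)$ exactly when
$\varphi\Aut_R(Y)\varphi^{-1}\le\Aut_P(\varphi(Y))$. This holds if $\varphi$
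extends to a morphism $R\to P$. Conversely, if it holds, then $\varphi$ has
an extension in $\Hom_\calf(R,S)$ by (II). For any such extension $\psi$,
each element of $\psi(R)$ acts on $\varphi(Y)$ as does some element of $P$,
so $\psi(R)\subseteq PC_S(\varphi(Y))=P$.

It remains to show that two extensions $\psi,\psi'\in\Hom_\calf(R,P)$ of the
same $\varphi$ have the same class. The last argument, with $\psi(R)$ in
place of $P$, gives $\psi'(R)=\psi(R)$. Thus
$\alpha=\psi^{-1}\psi'\in\Aut_\calf(R)$ is defined, and it has $p$-power
order by Lemma \ref{l:pgp}(b). By (I) and Sylow's theorem, there is an
isomorphism $\chi$ in $\calf$ from $R$ to a fully normalized subgroup such
that $\chi\alpha\chi^{-1}=c_s$ for some $s\in S$. Then
$s\in C_S(\chi(Y))\le\chi(Y)$, so $\alpha\in\Inn(R)$ and $[\psi']=[\psi]$.
\end{proof}

For a finite group $G$, the category $\calo_p(G)$ has the $p$-subgroups of
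$G$ as objects, and its morphisms $P\to Q$ are the cosets $Qg$ with
${}^gP\le Q$. For any $G$-set $X$, such a coset induces a map $X^Q\to X^P$,
$x\mapsto g^{-1}x$. The rule $Qg\mapsto g^{-1}Q$ identifies $\Mor(P,Q)$ with
$(G/Q)^P$, naturally in $P$.

For $Y\in\calf^c$, let $\caln_Y$ be the subcategory of $\calo$ whose objects
are the groups $R$ with $Y\le R\le N_S(Y)$, and whose morphisms are the
classes $[\psi]$ with $\psi(Y)=Y$. Set $\ov R=\Out_R(Y)\cong R/Y$ for each
object $R$. The following lemma is a version of
\cite[Proposition 3.2]{BLO2} and \cite[Lemma 1.12]{O}, proven here by
restricting a resolution.

\begin{Lem}\label{l:local}
Let $Y\in\calf^c$ be fully normalized, and set $G=\Out_\calf(Y)$.
\begin{enumerate}
\item[(a)] There is an equivalence of categories $\caln_Y\to\calo_p(G)$
which takes $R$ to $\ov R$, and takes $[\psi]\colon R\to R'$ to the coset
$\ov{R'}[\psi|_Y]$.
\item[(b)] Let $F$ be a functor on $\calo$ such that each $P$ with
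$F(P)\ne0$ contains exactly one member of $Y^\calf$. Then
$\hl{\calo}{*}(F)\cong\hl{\caln_Y}{*}(F|_{\caln_Y})$.
\end{enumerate}
\end{Lem}

\begin{proof}
\textbf{(a)} The classes in $X_{R'}$ with image $Y$ are the cosets
$\ov{R'}g$ for $g\in G$. Such a coset is fixed by $\ov R$ exactly when
${}^g\ov R\le\ov{R'}$, so the functor is fully faithful by Lemma
\ref{l:ext}. The groups $\ov R$ are the subgroups of $\Out_S(Y)$, which is a
Sylow $p$-subgroup of $G$ by (I). Hence the functor is essentially
surjective.

\smallskip
\textbf{(b)} Fix $P\in\calf^c$. The $G$-orbits in $X_P$ correspond to the
$P$-conjugacy classes of members of $Y^\calf$ contained in $P$. The
stabilizer of $[\varphi]\in X_P$ is isomorphic to the $p$-group
$\Out_P(\varphi(Y))\cong N_P(\varphi(Y))/\varphi(Y)$. So we can choose orbit
representatives $x_1,\dots,x_m$ (where $m\ge0$) whose stabilizers are of the
form $\ov{R_j}$, for objects $R_j$ of $\caln_Y$. By Lemma \ref{l:ext}, $x_j$
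extends to a morphism $[\psi_j]\colon R_j\to P$. Set $Y_j=\psi_j(Y)$. Then
$\psi_j(R_j)\le N_P(Y_j)$, with equality since the two groups have the same
order.

Now take $\ov R$-fixed points in $X_P\cong\coprod_jG/\ov{R_j}$. By (a) and
Lemma \ref{l:ext}, composition with the $[\psi_j]$ is a bijection
\[
\coprod_{j=1}^m\Mor_{\caln_Y}(R,R_j)\xrightarrow{\ \cong\ }\Mor_\calo(R,P)
\]
for each object $R$ of $\caln_Y$. Thus $K=\Z[\Mor_\calo(-,P)]$ restricts to
a projective functor on $\caln_Y$, and the restriction map
$\Hom(K,F)\to\Hom(K|_{\caln_Y},F|_{\caln_Y})$ is the map
\begin{equation}\label{e:res}
F(P)\longrightarrow\prod_{j=1}^mF(R_j)\cong\prod_{j=1}^mF(N_P(Y_j))
\end{equation}
induced by the $[\psi_j]$.

We claim that \eqref{e:res} is bijective. If $P$ contains no member of
$Y^\calf$, both sides are zero. If it contains exactly one, then $m=1$ and
$\psi_1$ is an isomorphism. If it contains more than one, then so does each
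$N=N_P(Y_j)$: either $N=P$, or there is $x\in N_P(N)\smallsetminus N$ by
Lemma \ref{l:pgp}(a), and then $Y_j\ne{}^xY_j\le N$. In this case both sides
are again zero.

Finally, resolve $\Z$ over $\calo$ by direct sums of representable functors.
The resolution restricts to a projective resolution of $\Z$ over $\caln_Y$,
and by the claim, the two resulting cochain complexes are isomorphic.
\end{proof}

\begin{Defi}
Let $G$ be a finite group and $V$ an $\F_p[G]$-module. Let $H^0V$ denote the
functor $P\mapsto V^P$ on $\calo_p(G)$. A subfunctor $F\subseteq H^0V$
amounts to a choice of subgroups $F(P)\le V^P$ such that
\[
gF(P)=F({}^gP)\quad(g\in G)\qquad\text{and}\qquad F(Q)\le F(P)\quad(P\le Q).
\]
For $P\le Q$, the \emph{transfer} $\tr_P^Q\colon V^P\to V^Q$ is given by
$\tr_P^Q(v)=\sum_{gP\in Q/P}gv$. We call $F$ \emph{closed under transfer} if
$\tr_P^Q(F(P))\le F(Q)$ for all $p$-subgroups $P\le Q$. Since transfers
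compose, it is enough to check this when $|Q:P|=p$.
\end{Defi}

Point (a) of the next lemma is a variant of \cite[Proposition 6.1]{JMO}, and
point (b) is a special case of the acyclicity theorem of \cite[\S\,5]{JM}.

\begin{Lem}\label{l:acyclic}
Let $G$ be a finite group, $V$ an $\F_p[G]$-module, and $F\subseteq H^0V$ a
subfunctor.
\begin{enumerate}
\item[(a)] If $F(P)=0$ whenever $P\ge O_p(G)$, then $\hl{}{k}(F)=0$ for all
$k\ge0$.
\item[(b)] If $F$ is closed under transfer, then $F$ is acyclic.
\end{enumerate}
\end{Lem}

\begin{proof}
Set $\Delta=G/T$, where $T$ is a Sylow $p$-subgroup. For $n\ge0$, the
functor $K_n(P)=\Z[(\Delta^{n+1})^P]$ is a direct sum of representable
functors, one for each $G$-orbit in $\Delta^{n+1}$. With the usual
alternating boundary map, $K_*(P)$ is the standard complex on the set
$\Delta^P$, which is nonempty by Sylow's theorem. So $K_*$ is a projective
resolution of $\Z$. Hence $\hl{}{*}(F)$ is the cohomology of the complex
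\[
C^n=\Hom(K_n,F)=\bigl\{\text{$G$-maps }f\colon\Delta^{n+1}\to V\bigm|
f(x)\in F(G_x)\text{ for all }x\bigr\},
\]
where $G_x$ is the stabilizer of $x$, and
$\delta f(x_0,\dots,x_{n+1})=\sum_i(-1)^if(x_0,\dots,\widehat{x_i},\dots,x_{n+1})$.

\smallskip
\textbf{(a)} Each $G_x$ is an intersection of Sylow $p$-subgroups, and so
contains $O_p(G)$. Thus $C^*=0$.

\smallskip
\textbf{(b)} For $n\ge1$, $f\in C^n$, and $x\in\Delta^n$, set
$hf(x)=\sum_{y\in\Delta}f(y,x)$. Then $hf$ is a $G$-map. The $G_x$-orbit of
$y$ contributes $\tr_{G_{(y,x)}}^{G_x}(f(y,x))$ to the sum, and this lies in
$F(G_x)$ by assumption. So $hf\in C^{n-1}$. The formula for $\delta$ gives
$h\delta f+\delta hf=|\Delta|f$, and $|\Delta|$ is invertible in $\F_p$.
Hence $H^n(C^*)=0$.
\end{proof}

\section{The Thompson subgroup and transfer}

\begin{Defi}
For a finite $p$-group $P$, let $d(P)$ be the largest order of an abelian
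subgroup, and let $\cala(P)$ be the set of abelian subgroups of that order.
The \emph{Thompson subgroup} $J(P)$ is the subgroup which they generate.
\end{Defi}

The subgroup $J(P)$ is characteristic in $P$, and the following are
immediate from the definition.
\begin{enumerate}
\item[(J1)] $C_P(A)=A$ for each $A\in\cala(P)$. Hence $C_P(J(P))\le J(P)$.
\item[(J2)] If $P\le Q$, then $d(P)\le d(Q)$. If also $d(P)=d(Q)$, then
$J(P)\le J(Q)$.
\item[(J3)] If $J(Q)\le P\le Q$, then $d(P)=d(Q)$ and $J(P)=J(Q)$.
\end{enumerate}

The only other thing we need to know about $J$ is the next lemma. Its proof
uses the familiar device, going back to Thompson, of exchanging part of an
abelian subgroup of maximal order for central elements.

\begin{Lem}\label{l:key}
Let $Y\trianglelefteq Q$ be finite $p$-groups with $J(Y)=Y\ne J(Q)$, and set
$V=\Omega_1(Z(Y))$. Let $L$ be the sum of the groups $\tr_P^Q(V^P)$, taken
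over all subgroups $P$ of index $p$ in $Q$ with $J(P)=Y$. Then $L=0$ if $p$
is odd, and $|L|\le2$ if $p=2$.
\end{Lem}

\begin{proof}
By (J3), $J(Q)\nleq Y$. So we can fix $A\in\cala(Q)$ and
$a\in A\smallsetminus Y$.

Suppose that $\tr_P^Q(z)\ne0$ for some $P$ as in the statement and some
$z\in V^P$. We have $A\nleq P$, since otherwise $A\in\cala(P)$ and
$A\le J(P)=Y$. Thus $Q=PA$, and $B=A\cap P$ has index $p$ in $A$. Also
$z\notin A$, since otherwise $PA=Q$ would centralize $z$, and we would have
$\tr_P^Q(z)=pz=0$.

It follows that $A^*=B\langle z\rangle$ is an abelian subgroup of $P$ of
order $|A|=d(Q)$. Hence $A^*\in\cala(P)$, and $A^*\le Y$. This has two
consequences. First, $B\le Y$, so $a\notin P$. Second, $V\le C_P(A^*)=A^*$
by (J1), so $V\cap B$ has index at most $p$ in $V$.

Since $a$ centralizes $V\cap B$, the group $(a-1)V$ has order at most $p$.
The $p$-element $a$ therefore acts trivially on it; that is, $(a-1)^2V=0$.
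Since $1,a,\dots,a^{p-1}$ represent the cosets of $P$ in $Q$,
\[
0\ne\tr_P^Q(z)=(1+a+\dots+a^{p-1})z=(a-1)^{p-1}z.
\]
So $p=2$, and $\tr_P^Q(z)$ is the unique nonzero element of $(a-1)V$. The
lemma follows, because $a$ was chosen independently of $P$ and $z$.
\end{proof}

\section{Proof of the main theorem}

By a \emph{family} in a finite group $G$, we mean a set $\calr$ of
$p$-subgroups which is closed under conjugation and under taking subgroups.
For $F\subseteq H^0V$, let $F_\calr\subseteq F$ be the subfunctor with
$F_\calr(P)=F(P)$ if $P\in\calr$, and $F_\calr(P)=0$ otherwise. The
following proposition turns the bound in Lemma \ref{l:key} into a vanishing
result. It is proven in Section \ref{s:trunc}.

\begin{Prop}\label{p:trunc}
Let $G$ be a finite group, $V$ an $\F_p[G]$-module, $F\subseteq H^0V$ a
subfunctor closed under transfer, and $\calr$ a family in $G$. For each
$p$-subgroup $Q\notin\calr$, set
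\[
E(Q)=\sum_{\substack{P\in\calr,\ P<Q\\ |Q:P|=p}}\tr_P^Q(F(P)).
\]
\begin{enumerate}
\item[(a)] If $E(Q)=0$ for all $Q\notin\calr$, then $\hl{}{k}(F_\calr)=0$
for all $k\ge1$.
\item[(b)] If $p=2$ and $|E(Q)|\le2$ for all $Q\notin\calr$, then
$\hl{}{k}(F_\calr)=0$ for all $k\ge2$.
\end{enumerate}
\end{Prop}

\begin{Thm}\label{t:main}
Let $\calf$ be a saturated fusion system over a finite $p$-group $S$. Then
$\hl{\calo(\calf^c)}{k}(\calz_\calf)=0$ if $k\ge2$, or if $k=1$ and $p$ is
odd.
\end{Thm}

\begin{proof}
The subfunctors $\Omega_i\calz_\calf$ form a finite filtration of
$\calz_\calf$. Multiplication by $p^i$ identifies
$\Omega_{i+1}\calz_\calf/\Omega_i\calz_\calf$ with the subfunctor
\[
\calz_i(P)=\Omega_1(p^iZ(P))
\]
of $\calz_\calf$. So we can fix $i\ge0$ and work with $\calz_i$.

Choose fully normalized representatives $Y_1,\dots,Y_n$ for the
$\calf$-conjugacy classes of subgroups $Y\le S$ with $J(Y)=Y$. Number them
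so that the pairs $(d(Y_j),|Y_j|)$ are lexicographically nondecreasing. By
(J3), $\calf^c$ is the disjoint union of the sets
\[
\calq_j=\{P\in\calf^c\mid J(P)\in Y_j^\calf\},
\]
and $d(P)=d(Y_j)$ for $P\in\calq_j$. Suppose $\varphi\in\Hom_\calf(P,Q)$,
where $P\in\calq_j$ and $Q\in\calq_\ell$. By (J2), either
$(d(P),|J(P)|)<(d(Q),|J(Q)|)$, or $\varphi(J(P))=J(Q)$. In both cases,
$j\le\ell$. We thus get a subfunctor of $\calz_i$ by replacing its values
outside $\calq_1\cup\dots\cup\calq_j$ with zero.

These subfunctors filter $\calz_i$, and the $j$-th quotient $M$ agrees with
$\calz_i$ on $\calq_j$ and is zero elsewhere. Fix $j$, and set $Y=Y_j$ and
$\calq=\calq_j$. It suffices to prove that $\hl{\calo}{k}(M)=0$ for all
$k\ge k(p)$.

\smallskip
\noindent\textbf{Case 1:} Assume that $Y$ is not centric. We first check
that $O_p(\Out_\calf(P))\ne1$ for each $P\in\calq$, as in
\cite[Lemma 3.4]{Ly}. By \eqref{e:move}, we may assume for this purpose that
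$J(P)=Y$. Set $C=C_S(Y)$, and note that $P$ normalizes $C$. Since $Y$ is
fully centralized and not centric, $C\nleq Y$. Since $C\cap P\le Y$ by (J1),
we get $P<PC$. So by Lemma \ref{l:pgp}(a), there is
$g\in N_C(P)\smallsetminus P$. The automorphism $c_g$ of $P$ is not inner,
because $C_S(P)\le P$. It lies in the kernel of the restriction map
$\Aut_\calf(P)\to\Aut(Y)$, which is a normal $p$-subgroup by (J1) and Lemma
\ref{l:pgp}(b). Thus $O_p(\Out_\calf(P))\ne1$.

Now list the $\calf$-conjugacy classes in $\calq$ by nondecreasing order of
their members. This filters $M$ by functors each of which is zero outside
one class $P^\calf$. Take $P$ fully normalized, and apply Lemma
\ref{l:local} with $P$ in the role of $Y$. The functor in question then has
the same higher limits as the functor on $\calo_p(\Out_\calf(P))$ with value
$\calz_i(P)$ at the trivial subgroup and value zero elsewhere. These all
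vanish by Lemma \ref{l:acyclic}(a).

\smallskip
\noindent\textbf{Case 2:} Assume that $Y$ is centric. If $P\in\calq$
contains $Y'\in Y^\calf$, then $d(Y')=d(P)$, so $Y'=J(Y')\le J(P)$ by (J2),
and $Y'=J(P)$ since the two groups have the same order. Thus Lemma
\ref{l:local}(b) applies to $M$, and an object $R$ of $\caln_Y$ lies in
$\calq$ if and only if $J(R)=Y$.

Set $G=\Out_\calf(Y)$, $D=Z(Y)$, and $V=\Omega_1(D)$. Define
$F\subseteq H^0V$ by
\[
F(H)=\Omega_1(p^i(D^H))
\]
for each $p$-subgroup $H\le G$. For $H\le K$, the transfer $V^H\to V^K$
extends, by the same formula, to a homomorphism $D^H\to D^K$. Hence $F$ is
closed under transfer.

Let $\calr$ be the set of all $G$-conjugates of the groups $\ov R$, for
objects $R$ of $\caln_Y$ with $J(R)=Y$. This is a family by (J3). If $\ov R$
and $\ov{R'}$ are $G$-conjugate, then by Lemma \ref{l:local}(a), there is an
isomorphism $R\to R'$ which takes $Y$ to itself. So for each object $R$ of
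$\caln_Y$,
\[
\ov R\in\calr\iff J(R)=Y\iff R\in\calq.
\]
Also, $Z(R)=D^{\ov R}$, since $C_S(Y)=D$. Therefore $M|_{\caln_Y}$ is the
composite of $F_\calr$ with the equivalence $\caln_Y\to\calo_p(G)$, and
Lemma \ref{l:local} gives
\[
\hl{\calo}{*}(M)\cong\hl{\calo_p(G)}{*}(F_\calr).
\]

Each $p$-subgroup of $G$ not in $\calr$ is conjugate to $\ov Q$ for some
object $Q$ of $\caln_Y$ with $J(Q)\ne Y$. The members of $\calr$ of index
$p$ in $\ov Q$ are the groups $\ov P$ with $|Q:P|=p$ and $J(P)=Y$. So in the
notation of Proposition \ref{p:trunc}, $E(\ov Q)$ is contained in the group
$L$ of Lemma \ref{l:key}. By that lemma, point (a) of the proposition
applies if $p$ is odd, and point (b) if $p=2$. Hence $\hl{\calo}{k}(M)=0$
for all $k\ge k(p)$.
\end{proof}

\begin{Rmk}
When $p=2$, the group $\hl{}{1}(\calz_\calf)$ need not vanish: it has order
$2$ for the fusion system of $A_6$ (see \cite[\S\,1]{GL1}). The above
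argument does show that it is elementary abelian, which is part of
\cite[Theorem 1.3]{GL2}. In the proof of Lemma \ref{l:key}, $Z(P)\le A^*$,
so $pZ(P)\le B$ and $z\notin pZ(P)$. Thus for $i\ge1$, Proposition
\ref{p:trunc}(a) applies in Case 2 even when $p=2$. Hence
$\calz_\calf/\Omega_1\calz_\calf$ is acyclic, and $\hl{}{1}(\calz_\calf)$ is
a quotient of $\hl{}{1}(\Omega_1\calz_\calf)$.
\end{Rmk}

\section{Proof of Proposition \ref{p:trunc}}\label{s:trunc}

We keep the notation of the proposition. The only earlier result used in
this section is Lemma \ref{l:acyclic}(b).

\begin{proof}[Proof of Proposition \ref{p:trunc}]
Extend $E$ to all $p$-subgroups of $G$ by setting $E(P)=F(P)$ for
$P\in\calr$. Then $E(Q)\le F(Q)$ for all $Q$, since $F$ is closed under
transfer. Also, $gE(Q)=E({}^gQ)$ for all $g\in G$. Under either hypothesis,
$|E(Q)|\le p$ when $Q\notin\calr$.

\smallskip
\noindent\textbf{Step 1:} We show that $E$ is a subfunctor of $H^0V$; that
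is, $E(Q)\le E(Q')$ whenever $Q'\le Q$. If $Q'\in\calr$, then
$E(Q)\le F(Q)\le F(Q')=E(Q')$.

If $Q'\notin\calr$, then $Q\notin\calr$. Let $P\in\calr$ have index $p$ in
$Q$, and set $P'=P\cap Q'\in\calr$. Since $Q'\nleq P$, we have $Q=Q'P$. So
$|Q':P'|=p$, and coset representatives for $P'$ in $Q'$ are also coset
representatives for $P$ in $Q$. Hence
\[
\tr_P^Q(F(P))=\tr_{P'}^{Q'}(F(P))\le\tr_{P'}^{Q'}(F(P'))\le E(Q').
\]
Summing over $P$ gives $E(Q)\le E(Q')$.

\smallskip
\noindent\textbf{Step 2:} We show that $E$ is closed under transfer. Let
$P<Q$ be $p$-subgroups with $|Q:P|=p$. If $Q\in\calr$, then $E$ agrees with
$F$ at $P$ and at $Q$, so there is nothing to prove. If $P\in\calr$ and
$Q\notin\calr$, then $\tr_P^Q(E(P))\le E(Q)$ by definition.

Finally, suppose $P\notin\calr$. Since $Q$ normalizes $P$, it acts on
$E(P)$, and the action is trivial because $|E(P)|\le p$. So $\tr_P^Q$ is
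multiplication by $p$ on $E(P)$, and hence is zero there.

By Lemma \ref{l:acyclic}(b), $E$ is acyclic. This proves (a), since in that
case $E=F_\calr$.

\smallskip
\noindent\textbf{Step 3:} Now assume the hypotheses of (b), and set
$\calr'=\calr\cup\{Q\mid E(Q)\ne0\}$. This is a family by Step 1. The
functor $E/F_\calr$ takes values of order $2$ on
$\calr'\smallsetminus\calr$, and is zero elsewhere. Each morphism between
members of $\calr'\smallsetminus\calr$ induces an injection, since
$E\subseteq H^0V$, and hence an isomorphism. As there is only one
isomorphism between two groups of order $2$, it follows that
\[
E/F_\calr\cong I_{\calr'}/I_\calr,
\]
where $I=H^0\F_2$ is the fixed point functor of the trivial module.

On the trivial module, $\tr_P^Q$ is multiplication by $|Q:P|$, which is zero
for $P<Q$. So $I_\calr$ and $I_{\calr'}$ are closed under transfer, and are
acyclic by Lemma \ref{l:acyclic}(b). By the long exact sequence, their
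quotient $E/F_\calr$ is acyclic as well. Thus for $k\ge2$, the outer terms
of the exact sequence
\[
\hl{}{k-1}(E/F_\calr)\longrightarrow\hl{}{k}(F_\calr)\longrightarrow\hl{}{k}(E)
\]
are zero, and so $\hl{}{k}(F_\calr)=0$.
\end{proof}

\begin{thebibliography}{BLO2}

\bibitem[AKO]{AKO} M. Aschbacher, R. Kessar, and B. Oliver, \emph{Fusion
systems in algebra and topology}, London Math. Soc. Lecture Note Ser. 391,
Cambridge Univ. Press (2011).

\bibitem[BLO1]{BLO2} C. Broto, R. Levi, and B. Oliver, The homotopy theory
of fusion systems, J. Amer. Math. Soc. 16 (2003), 779--856.

\bibitem[BLO2]{BLO3} C. Broto, R. Levi, and B. Oliver, Discrete models for
the $p$-local homotopy theory of compact Lie groups and $p$-compact groups,
Geom. Topol. 11 (2007), 315--427.

\bibitem[Ch]{Ch} A. Chermak, Fusion systems and localities, Acta Math. 211
(2013), 47--139.

\bibitem[DP]{DP} A. D\'\i az and S. Park, Mackey functors and sharpness for
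fusion systems, Homology Homotopy Appl. 17 (2015), 147--164.

\bibitem[Gl]{Gl} G. Glauberman, Global and local properties of finite
groups, in \emph{Finite simple groups}, Academic Press (1971), 1--64.

\bibitem[GL1]{GL1} G. Glauberman and J. Lynd, Control of fixed points and
existence and uniqueness of centric linking systems, Invent. Math. 206
(2016), 441--484.

\bibitem[GL2]{GL2} G. Glauberman and J. Lynd, Rigid automorphisms of linking
systems, Forum Math. Sigma 9 (2021); arXiv:1909.13370.

\bibitem[JM]{JM} S. Jackowski and J. McClure, Homotopy decomposition of
classifying spaces via elementary abelian subgroups, Topology 31 (1992),
113--132.

\bibitem[JMO]{JMO} S. Jackowski, J. McClure, and B. Oliver, Homotopy
classification of self-maps of $BG$ via $G$-actions, Ann. of Math. 135
(1992), 183--270.

\bibitem[Ly]{Ly} J. Lynd, Cohomology of subfunctors of the center functor,
preprint, arXiv:2612.42066.

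\bibitem[McL]{McL} J. McLaughlin, Some subgroups of $SL_n(\F_2)$, Illinois
J. Math. 13 (1969), 108--115.

\bibitem[MS]{MS} U. Meierfrankenfeld and B. Stellmacher, The general
FF-module theorem, J. Algebra 351 (2012), 1--63.

\bibitem[O]{O} B. Oliver, Existence and uniqueness of linking systems:
Chermak's proof via obstruction theory, Acta Math. 211 (2013), 141--175.

\end{thebibliography}

\end{document}
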